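# Uniqueness and nondegeneracy of ground states for the biharmonic NLS in dimensions one, two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of $\Delta^2Q+Q=|Q|^{p-1}Q$ on $\mathbb R^n$ is unique up to symmetries and nondegenerate, for $n\le3$ and every odd integer $p\ge3$, and for the mass-critical cubic equation in $\mathbb R^4$. These ground states change sign. In one dimension we also treat mixed dispersion, the Kawahara equation, and $(-\Delta)^s$ with $1<s<2$. The starting point is the Fourier-positivity method of Bugiera, Lenzmann and Sok.

## 1. Introduction

A *ground state* of
$$\Delta^2Q+Q=|Q|^{p-1}Q,\qquad Q\in H^2(\mathbb R^n;\mathbb C),\tag{1}$$
is a nonzero solution of least action. Up to scaling, ground states are the optimizers of the Gagliardo–Nirenberg inequality
$$\|u\|_{p+1}\le C\|\Delta u\|_2^{\theta}\|u\|_2^{1-\theta},\qquad \theta=\frac{n(p-1)}{4(p+1)}.\tag{2}$$
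They determine the thresholds for global existence and blowup for the biharmonic NLS [FIP, BL].

**Previous results.** For $(-\Delta)^s$ in place of $\Delta^2$, uniqueness and nondegeneracy are known for $s=1$ (Kwong [Kw]) and for $0<s<1$ (Frank–Lenzmann [FL], Frank–Lenzmann–Silvestre [FLS]). For $\Delta^2-\beta\Delta+1$ they are known when $n=1$ and $\beta\ge2$ [AT, BCT, BCSN]. There are also perturbative results for large $\beta$ [BCSN, KM]. These results concern positive solutions, whereas solutions of (1) change sign.

For (1) with odd $p$, Lenzmann and Sok [LS] proved that ground states are radial. Bugiera, Lenzmann and Sok [BLS] proved evenness for general symbols, and uniqueness for *linear* ground states. Uniqueness for (2) is raised in [LS, Remark 4 after Theorem 2]; see also the recent discussion in [FZ]. To my knowledge, neither uniqueness nor nondegeneracy was known for (1), for any pair $(n,p)$.

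**New results.** For an equation $m(D)Q=Q^p$ and a real ground state $Q$, put
$$L_+=m(D)-pQ^{p-1},\qquad L_-=m(D)-Q^{p-1}.$$
Call $Q$ *nondegenerate* if $\ker L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_nQ\}$ and $\ker L_-=\operatorname{span}\{Q\}$ in $L^2$.

**Theorem 1.** *Let $n\in\{1,2,3\}$ and let $p\ge3$ be an odd integer, or let $(n,p)=(4,3)$. The ground state of (1) is unique up to translation and phase, and it is nondegenerate. Hence the optimizer of (2) is unique up to translations, dilations and scalar multiples.*

This includes every mass-subcritical or mass-critical equation (1) with odd $p$.

**Theorem 2.** *Let $n=1$, and let $m(\xi)=\xi^4+\beta\xi^2+1$ with $\beta>-2$, or $m(\xi)=|\xi|^{2s}+1$ with $1<s<2$. Consider $m(D)Q=|Q|^{p-1}Q$ with odd $p\ge3$, or the real equation $m(D)Q=Q^2$. The ground state is unique up to symmetries, and once it is centered, $L_+$ has no even kernel. It is nondegenerate if $\beta\ge0$, and in the fractional case.*

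I do not settle the other pairs $(n,p)$ with $n\ge4$, other exponents $p$, or the odd kernel for $\beta<0$.

**Method.** The idea of [BLS] is to replace $u$ by $u^\bullet=\mathcal F^{-1}|\hat u|$ and to apply Perron–Frobenius theory in Fourier space. We apply it to the ground state, to the linearized operator and, for $n=1$, to the difference of two ground states.

For $n\ge2$ this leaves a radial problem. There we replace Sturm oscillation theory by a trace bound in the spirit of Bargmann and Birman–Schwinger. A second ground state, or a radial zero mode, would force the radial reproducing kernel of $H^2$ to be larger than it is. Every numerical constant below comes from an explicit elementary expression. No differential equation is solved numerically.

## 2. Positivity in Fourier space

Let $m$ be one of the symbols above, with $m=1+|\xi|^4$ in Theorem 1. We use $\hat u(\xi)=\int e^{-ix\cdot\xi}u\,dx$ and normalize convolution so that $\widehat{uv}=\hat u*\hat v$. Put
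$$q=p+1,\qquad \|u\|^2=\langle u,u\rangle=(2\pi)^{-n}\!\int m|\hat u|^2,\qquad F=\sup_{\|u\|=1}\int|u|^q .$$
For $p=2$, functions are real and $|u|^q$, $|u|^{p-1}u$ are replaced by $u^3$, $u^2$.

It is standard that maximizers exist, belong to every $H^l$, and satisfy
$$F\,m(D)u=|u|^{p-1}u.\tag{3}$$
The ground states are exactly the functions $Q=F^{-1/(p-1)}u$; see [BLS, §§1–2].

**Lemma 3.** *Let $K>0$ be a symmetric kernel on an open set $\Omega\subset\mathbb R^n$. Suppose $z>0$ satisfies $mz=\int_\Omega K(\cdot,\eta)z(\eta)\,d\eta$. Then every solution $h\in L^2(\Omega,m\,d\xi)$ of this equation is a multiple of $z$.*

*Proof.* Expanding the square gives
$$\frac12\iint K\,z(\xi)z(\eta)\Big|\frac hz(\xi)-\frac hz(\eta)\Big|^2=\int m|h|^2-\iint K\,h(\eta)\overline{h(\xi)}=0.\qquad\square$$

The next lemma is essentially contained in [BLS, LS].

**Lemma 4.** *After a translation and a change of phase, a maximizer has a continuous, even, strictly positive Fourier transform $f$. If $m$ is strictly increasing in $|\xi|$, then $f$ and its convolution powers are radial and strictly decreasing.*

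*Proof.* By (3), $\hat u$ is continuous. Put $f=|\hat u|$ and $\tilde f=f(-\cdot)$, and let $p$ be odd. The integral $\int|u|^q$ is the value at $0$ of a convolution of $q/2$ copies of $\hat u$ and $q/2$ copies of $\overline{\hat u(-\cdot)}$. By the triangle inequality, $u^\bullet$ is also a maximizer. Hence
$$Fmf=w*f,\qquad w=(f*\tilde f)^{*(p-1)/2}.$$
The open set $\Omega=\{f>0\}$ therefore contains $\Omega+(\Omega-\Omega)$. Since $\Omega-\Omega$ contains a ball about $0$, we get $\Omega=\mathbb R^n$.

Equality in the triangle inequality forces the continuous phase $\zeta=\hat u/f$ to satisfy $\zeta(\xi)\zeta(\eta)=\zeta(\xi+\eta)\zeta(0)$. So $\zeta$ is a constant times a character. As $w$ is even, $\tilde f$ solves the same linear equation as $f$, and Lemma 3 gives $\tilde f=f$.

For $p=2$, $f$ is automatically even and $Fmf=f*f$. The same argument applies, with $\zeta(0)=1$.

Now let $m$ be strictly increasing. Replacing $f$ by its symmetric decreasing rearrangement $f^*$ does not decrease $f^{*q}(0)$, by the Brascamp–Lieb–Luttinger inequality. It strictly decreases $\int mf^2$ unless $f=f^*$ (see [LS]). Thus $f=f^*$.

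Let $H$ be an open half-space containing $0$, with reflection $\sigma$. For radial $g,h$,
$$(g*h)(\xi)-(g*h)(\sigma\xi)=(2\pi)^{-n}\!\int_H\big(g(\xi-\eta)-g(\xi-\sigma\eta)\big)\big(h(\eta)-h(\sigma\eta)\big)d\eta .$$
So convolution preserves the class of radially nonincreasing functions, and also the class of strictly decreasing ones. Hence $f=f^{*p}/(Fm)$ is strictly decreasing, and so are its convolution powers. $\square$

From now on, maximizers and ground states are normalized as in Lemma 4.

**Lemma 5.** *We have $\ker L_-=\operatorname{span}\{Q\}$. If $m$ is strictly increasing in $|\xi|$, every $v\in\ker L_+$ that is $L^2$-orthogonal to all $\partial_iQ$ is radial.*

*Proof.* The first claim is Lemma 3 with $z=\hat Q$.

For the second, fix a unit vector $e$ and let $\sigma$ be the reflection in $e^\perp$. By Lemma 4, $W=\widehat{pQ^{p-1}}$ is strictly decreasing. On $\sigma$-odd functions, convolution with $W$ therefore has the strictly positive kernel
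$$(2\pi)^{-n}\big(W(\xi-\eta)-W(\xi-\sigma\eta)\big)\quad\text{on }\Omega=\{\xi\cdot e>0\}.$$
Since $L_+\partial_eQ=0$, Lemma 3 applies with $z=(\xi\cdot e)\hat Q$. Thus $v-v\circ\sigma$ is a multiple of $\partial_eQ$, and it vanishes by orthogonality. This holds for every $e$. $\square$

It remains to exclude a second normalized ground state and a real radial (for $n=1$, even) element of $\ker L_+$.

## 3. One dimension

**Lemma 6.** *Let $m$ be as in Theorem 2 and let $V$ be real, even, bounded and continuous. Suppose $\mathcal E(u)=\|u\|^2-\int Vu^2$ is nonnegative on real odd functions, and $\mathcal E(\varphi)<0$ for some real even $\varphi\in H^2$. Then $m(D)-V$ has no even kernel.*

*Proof.* Let $u\in H^2$ be real and even, with $u(0)=0$. Then $u'(0)=0$, so the odd function $u^o=\operatorname{sgn}(x)u$ belongs to $H^2$. In the fourth-order case, $\mathcal E(u)=\mathcal E(u^o)$.

In the fractional case, apply the Gagliardo formula for the $\dot H^{s-1}$ inner product to $u'1_{x>0}$ and $u'1_{x<0}$ (compare [MN]). With positive constants $c_s,c_s'$,
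$$\mathcal E(u)-\mathcal E(u^o)=c_s\int_0^\infty\!\!\int_0^\infty\frac{u'(x)u'(y)}{(x+y)^{2s-1}}dx\,dy=c_s'\int_0^\infty t^{2s-2}\Big(\int_0^\infty e^{-tx}u'\,dx\Big)^2dt .$$
This is positive unless $u=0$. In both cases $\mathcal E(u)\ge\mathcal E(u^o)\ge0$.

Let $v$ be a real even kernel element; it belongs to $H^2$. If $v(0)\ne0$, some $\varphi-cv$ vanishes at $0$ and has energy $\mathcal E(\varphi)<0$, which is impossible. So $v(0)=0$ and $\mathcal E(v)=\mathcal E(v^o)=0$.

In the fractional case this gives $v=0$. In the fourth-order case, $v^o$ minimizes $\mathcal E$ among odd functions. It therefore solves the equation and is $C^3$, which forces $v''(0)=0$. All four Cauchy data of $v$ vanish at $0$, so $v=0$. $\square$

*Proof of Theorem 2.* Odd functions are orthogonal to $Q$. The second-order condition for a maximizer therefore gives $L_+\ge0$ on odd functions. Also $\int QL_+Q=-(p-1)\|Q\|^2<0$. Lemmas 5 and 6 give the assertions about kernels.

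Suppose $Q_1\neq Q_2$ are normalized ground states. Then $v=Q_1-Q_2$ is even and solves $m(D)v=Vv$, where
$$V=\sum_{l=0}^{p-1}Q_1^lQ_2^{p-1-l}=p\int_0^1(tQ_1+(1-t)Q_2)^{p-1}dt\le\frac p2\big(Q_1^{p-1}+Q_2^{p-1}\big).$$
The inequality holds by convexity of $x^{p-1}$. It shows that $\mathcal E\ge0$ on odd functions.

By Lemma 4, $\hat V>0$. Since $\|Q_1\|=\|Q_2\|$ and $\hat Q_i>0$, the function $\hat v$ changes sign. Consequently $\mathcal E(v^\bullet)<\mathcal E(v)=0$. Lemma 6 with $\varphi=v^\bullet$ gives $v=0$, a contradiction. $\square$

This also proves Theorem 1 for $n=1$.

## 4. Two criteria in higher dimensions

From now on $n\ge2$, $m=1+|\xi|^4$ and $p$ is odd. Let $j(|x|)$ be the average of $e^{ix\cdot\theta}$ over $\theta\in S^{n-1}$. For radial $u$ and $r>0$ we have $u(r)=\langle u,\Phi_r\rangle$, where $\hat\Phi_r=j(r|\xi|)/m$. Define
$$k(r)=\|\Phi_r\|^2=(2\pi)^{-n}\int\frac{j(r|\xi|)^2}{1+|\xi|^4}\,d\xi ,$$
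and regard $k$ as a radial function on $\mathbb R^n$. By Bessel's inequality, $e_1^2+e_2^2\le k$ for any orthonormal real radial $e_1,e_2$.

If the conclusion of Theorem 1 fails, one of two alternatives holds.

**(D) There is a real radial $v\in\ker L_+$ with $\|v\|=1$.** Then $Fm(D)v=pu^{p-1}v$. Together with (3), this gives $\langle u,v\rangle=0$ and $\int u^{p-1}v^2=F/p$. Hence
$$\int k\,u^{q-2}\ge(1+1/p)F.\tag{4}$$

**(N) There are two normalized maximizers $u_1\ne u_2$.** Fourier positivity gives $\kappa=\langle u_1,u_2\rangle\in(0,1)$. By (3) and Bessel's inequality,
$$\int u_1^pu_2=\int u_1u_2^p=\kappa F,\qquad k\ge R(u_1,u_2),\quad\text{where } R(x,y)=\frac{x^2+y^2-2\kappa xy}{1-\kappa^2}.\tag{5}$$

**Proposition 7.** *Let $p=3$. Suppose that, for all normalized maximizers $u_1,u_2$ (possibly equal), $\omega=(u_1^2+u_2^2)/2$ satisfies*
$$\int k\omega\le aF+b\sqrt F\,\|\omega\|_2,$$
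*where $a+b<4/3$ and $a+b/\sqrt2<1$. Then neither (D) nor (N) holds.*

*Proof.* Taking $\omega=u^2$ contradicts (4).

In case (N), put $z=\|\omega\|_2/\sqrt F\in[1/\sqrt2,1]$. Then $\int u_1^2u_2^2=(2z^2-1)F$ and $\int\omega u_1u_2=\kappa F$. Cauchy–Schwarz gives $\kappa^2\le z^2(2z^2-1)$, that is, $1-\kappa^2\ge(1-z^2)(1+2z^2)$. Therefore
$$a+bz\ge\frac1F\int R\,\omega=2-\frac{2(1-z^2)}{1-\kappa^2}\ge\frac{4z^2}{1+2z^2}.$$
The right side is concave on $[1/\sqrt2,1]$, with endpoint values $1$ and $4/3$. This contradicts the hypotheses. $\square$

For higher powers we need a two-point inequality.

**Lemma 8.** *Let $p\ge5$ be odd, $0\le\kappa<1$ and $x,y\in\mathbb R$. Put $N=\big(\frac{x^q+y^q}2\big)^{1/q}$ and $E=(x-y)(x^p-y^p)$. Then*
$$N^{q-2}R(x,y)\ge N^q+\frac{E}{2p(1-\kappa)}.$$

*Proof.* By homogeneity and symmetry, assume $N=1$ and $x\ge1\ge|y|$.

*Case $y\ge0$.* We first show that
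$$E\le4p(x-1)(1-y).\tag{6}$$
Write $x^q=1+\varepsilon$, $y^q=1-\varepsilon$ and $\delta=1/q\le1/6$. By continuity we may assume $0<\varepsilon<1$. The series
$$B(\varepsilon)=\frac{1-(1-\varepsilon)^\delta}{\delta\varepsilon}=\sum_{l\ge0}b_l\varepsilon^l$$
has $b_0=1$ and increasing ratios $b_{l+1}/b_l=(l+1-\delta)/(l+2)$. Kaluza's theorem [Ka] states that the reciprocal of a series with positive log-convex coefficients has nonpositive coefficients in all positive degrees. The quadratic coefficient of $1/B$ is $-(1-\delta^2)/12<-0.08$. Hence
$$\frac{x-y}{(x-1)(1-y)}=\frac1{\delta\varepsilon}\Big(\frac1{B(\varepsilon)}+\frac1{B(-\varepsilon)}\Big)\le\frac{2(1-0.08\varepsilon^2)}{\delta\varepsilon}.$$
The odd series $x^p-y^p=(1+\varepsilon)^{1-\delta}-(1-\varepsilon)^{1-\delta}$ has positive coefficients with sum $2^{1-\delta}$, and $2^{-\delta}/(1-\delta)<1.07$. So
$$x^p-y^p\le2(1-\delta)\varepsilon(1+0.07\varepsilon^2).$$
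Multiplying the two bounds gives (6).

With $a=(x+y)/2$ and $b=(x-y)/2$, (6) reads $E\le4p(b^2-(1-a)^2)$. Since $R=\frac{2a^2}{1+\kappa}+\frac{2b^2}{1-\kappa}$, we obtain
$$R-\frac E{2p(1-\kappa)}\ge\frac{2a^2}{1+\kappa}+\frac{2(1-a)^2}{1-\kappa}\ge1 .$$

*Case $y=-t<0$.* Here $E=2+xt(x^{q-2}+t^{q-2})\le2(1+xt)$. Using $\kappa^2-\kappa/p\ge-1/(4p^2)$, we get
$$\begin{aligned}(1-\kappa^2)\Big(R-1-\frac E{2p(1-\kappa)}\Big)&\ge x^2+t^2-\frac{xt}p-\Big(1+\frac1{2p}\Big)^2\\&\ge\Big(1-\frac1{2p^2}\Big)\Big(x^2+\frac{t^2}2\Big)-\Big(1+\frac1{2p}\Big)^2 .\end{aligned}$$
Now $(x^2+t^2/2)^{q/2}\ge x^q+\frac q4x^{q-2}t^2\ge2$. Taking logarithms, it suffices that $\frac{2\ln2}{p+1}\ge\frac1p+\frac1{2p^2-1}$, which holds for $p\ge5$. $\square$

For $n=2,3$, $k(0)$ is finite. Put
$$\mu=\frac q2,\qquad\chi=\frac k{k(0)},\qquad G(\vartheta)=\frac{1}{(2\pi)^nk(0)}\int\frac{e^{-\vartheta|\xi|^2}}{1+|\xi|^4}\,d\xi .$$

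**Proposition 9.** *Let $n\in\{2,3\}$ and $p\ge5$. Neither (D) nor (N) holds if, for some $\vartheta>0$,*
$$\int_{\mathbb R^n}\chi^\mu<(2\pi\vartheta)^{n/2}\,G(\vartheta)^\mu\exp\frac{(n+1)p+1}{2p+1}.\tag{7}$$

*Proof.* In case (N), apply Lemma 8 to $(u_1,u_2)$. By (5), $\int N^q=F$ and $\int E=2(1-\kappa)F$. So $\int kN^{q-2}\ge(1+1/p)F$. In case (D) the same holds with $N=|u|$. In either case, Hölder's inequality gives
$$\int k^\mu\ge(1+1/p)^\mu F .$$

Let $g$ be the centered Gaussian probability density with covariance $\vartheta I$, and let $e=m(D)^{-1}g$. Then $\|e\|^2=k(0)G(\vartheta)$ and $\|e\|^2=\int eg\le\|e\|_q\|g\|_{q/p}$. Therefore
$$F\ge\frac{\|e\|^q}{\|g\|_{q/p}^q}=k(0)^\mu G(\vartheta)^\mu(2\pi\vartheta)^{n/2}(1+1/p)^{np/2}.$$
Since $\ln(1+1/p)\ge2/(2p+1)$, these two bounds contradict (7). $\square$

## 5. The cubic equation for $n=2,3,4$

We verify the hypothesis of Proposition 7. Stationarity under dilations gives $\|u\|_2^2=1-n/8$ for every maximizer. With Lemma 4, this gives
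$$0\le\hat\omega\le1-n/8 .$$
Testing with $e^{-\tau|x|^2/2}$ gives
$$F^{-1}\le(2\pi/\tau)^{n/2}\big(1+n(n+2)\tau^2/4\big)^2 .$$
The choices $\tau^2=1/6,\ 4/25,\ 1/6$ yield $F^{-1}\le M$, with $M$ as in the table below.

Let $\theta_1,\theta_2$ be independent uniform unit vectors. Then $j(\rho|x|)^2=\mathbb E\,e^{i\rho x\cdot(\theta_1+\theta_2)}$. The variable $|\theta_1+\theta_2|/2$ has density proportional to $t^{n-2}(1-t^2)^{(n-3)/2}$ on $(0,1)$. Integrating in $\rho$, and using Plancherel for the second identity, we find
$$\int k\omega=\alpha_n\int_0^\infty\hat\omega(2\eta)\phi_n(\eta)\eta^{n-2}d\eta,\qquad\|\omega\|_2^2=s_n\int_0^\infty\hat\omega(2\eta)^2\eta^{n-1}d\eta .$$
Here $(\alpha_n,s_n)=(\frac1{2\pi},\frac2\pi),\ (\frac1{\pi^2},\frac4{\pi^2}),\ (\frac1{\pi^2},\frac2{\pi^2})$ for $n=2,3,4$, and
$$\phi_2=\operatorname{Im}(\eta^2-i)^{-1/2},\qquad\phi_3=\int_\eta^\infty\frac{d\rho}{1+\rho^4},\qquad\phi_4=\operatorname{Re}\sqrt{\eta^2+i}-\eta .$$

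Suppose $\phi_n\ge\lambda\eta$ on $(0,\eta_0)$. On that interval, split off $\phi_n-\lambda\eta$ and use $\hat\omega\le1-n/8$. Apply Cauchy–Schwarz to the rest. This gives the estimate of Proposition 7 with
$$a=\alpha_n(1-n/8)MA,\qquad b^2=\alpha_n^2MB/s_n,$$
where
$$A=\int_0^{\eta_0}(\phi_n-\lambda\eta)\eta^{n-2}d\eta,\qquad B=\frac{\lambda^2\eta_0^n}n+\int_{\eta_0}^\infty\phi_n^2\eta^{n-3}d\eta .$$

The following facts verify $\phi_n\ge\lambda\eta$ and bound $A$ and $B$. We write $\eta^2=\sinh t$.

* **$n=2$.** The function $\phi_2=e^{-t/2}/(\sqrt2\cosh t)$ is decreasing, so $0.68\le\phi_2\le2^{-1/2}$ on $[0,\frac14]$. With $z=(\sqrt{257}-1)/16$,
$$\int_{1/4}^\infty\frac{\phi_2^2}\eta\,d\eta=\tfrac12(\operatorname{artanh}z-\arctan z)<0.49 .$$

* **$n=3$.** We have $\frac\pi{2\sqrt2}-\eta\le\phi_3\le\frac\pi{2\sqrt2}-\eta+\frac{\eta^5}5$. Plancherel and formula (8) below give
$$\int_0^\infty\phi_3^2\,d\eta=4\pi^2\int_{\mathbb R^3}k^2=\frac{\sqrt2\,\pi}8\Big(\frac\pi2-\ln2\Big).$$

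* **$n=4$.** Here $\phi_4=e^{t/2}/\sqrt2-\eta$. So $0.7071-\eta\le\phi_4\le0.7072-\eta+0.4\eta^2$ on $[0,0.3]$. With $z=e^t$,
$$\int_0^\infty\phi_4^2\,\eta\,d\eta=\frac14\int_1^\infty\Big(z-\frac1{2z}-\sqrt{z^2-1}\Big)(1+z^{-2})\,dz=\frac{1-\ln2}8 .$$

The last four columns of the table are the resulting upper bounds.

| $n$ | $M$ | $\eta_0$ | $\lambda$ | $A$ | $B$ | $a$ | $b$ |
|---|---|---|---|---|---|---|---|
| 2 | 27.37 | 0.25 | 2.7 | 0.093 | 0.718 | 0.31 | 0.89 |
| 3 | 159.4 | 0.3 | 2.7 | 0.0167 | 0.274 | 0.17 | 1.06 |
| 4 | $96\pi^2$ | 0.3 | 1.35 | 0.00181 | 0.0303 | 0.09 | 1.21 |

In each row $a+b\le1.30$ and $a+b/\sqrt2<0.95$. This proves Theorem 1 for $p=3$.

## 6. Higher powers for $n=3$

We verify (7) for every integer $\mu\ge3$. Since $j(r)=\sin r/r$, the residue theorem gives, with $t=\sqrt2\,r$,
$$k(0)=\frac1{4\sqrt2\,\pi},\qquad\chi=\frac{\psi(t)}{t^2},\qquad\psi(t)=1-e^{-t}(\cos t+\sin t).\tag{8}$$
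Thus $\int\chi^\mu=\sqrt2\,\pi I_\mu$, where $I_\mu=\int_0^\infty\chi^\mu t^2dt$.

**Upper bound for $I_\mu$.** We have $\psi'=2e^{-t}\sin t$ and $0\le\psi\le1+e^{-\pi}<1.05$. We claim that $\psi\le t^2e^{-2t/3}$ on $[0,4]$. On $[0,2]$, compare derivatives using
$$\frac{\sin t}t\le1-\frac{t^2}9\le\Big(1-\frac t3\Big)e^{t/3}.$$
On $[2,4]$, the log-concave function $t^2e^{-2t/3}$ exceeds $1.05$, because it does so at both endpoints. Therefore
$$I_\mu\le\int_0^\infty\psi\,e^{-2(\mu-1)t/3}dt+\int_4^\infty\frac{1.05^\mu}{t^{2\mu-2}}dt=\frac{27}{4\mu^3+6\mu-10}+\frac{64}{2\mu-3}\Big(\frac{1.05}{16}\Big)^\mu .$$
For $\mu\ge4$ the first term is at most $\frac{27}{4\mu^3}-\frac{27}{8\mu^5}$, and the second is less than $\mu^{-5}$. Hence
$$I_3<0.239,\qquad I_\mu\le\frac{27}{4\mu^3}\quad(\mu\ge4).\tag{9}$$

**Lower bound for $G$.** The Green function of $\Delta^2+1$ is $k(0)e^{-s}\sin s/s$, with $s=r/\sqrt2$. So $G(\vartheta)=\mathbb E[e^{-S}\sin S/S]$, where $S=\sqrt\vartheta\,|Z|$ and $Z$ is a standard Gaussian vector in $\mathbb R^3$.

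The seventh derivative of $e^{-s}\sin s$ is $-8(1-\psi(s))\ge-8$. Taylor's theorem gives
$$\frac{e^{-s}\sin s}s\ge1-s+\frac{s^2}3-\frac{s^4}{30}+\frac{s^5}{90}-\frac{s^6}{630}.$$
Choose $\vartheta=\pi x^2/8$ with $x=3/\mu$, so that $\mathbb ES=x$. Then
$$G(\vartheta)\ge P:=1-x+\vartheta-\frac{\vartheta^2}2+\frac4{15}x\vartheta^2-\frac{\vartheta^3}6 .$$
We check that $P\ge e^{-1.06x}$.

* For $x=1$, $P>0.3466>e^{-1.06}$.
* For $x=3/4$, $P>0.454>e^{-0.795}$.
* For $x\le0.6$, drop the last two terms of $P$, whose sum is positive. Bound the exponential above by its quartic Taylor polynomial. This gives
$$P-e^{-1.06x}\ge x\,(0.06-0.17x+0.198x^2-0.13x^3).$$
The cubic factor is decreasing and is positive at $0.6$.

Thus $G(\vartheta)^\mu\ge e^{-3.18}$, and (7) follows if
$$\frac{4\mu^3}{27}I_\mu<\frac{\pi^2}{2\sqrt2}\exp\Big(-1.18-\frac1{2p+1}\Big).$$
The right side exceeds $0.97$ for $p=5$ and exceeds $1$ for $p\ge7$. By (9), the left side is at most $0.956$ and $1$, respectively. This proves Theorem 1 for $n=3$.

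## 7. Higher powers for $n=2$

Here $j=J_0$ and $k(0)=1/8$. Put $y=r^2/2$, $\Lambda=\ln(1/y)$ and $c=2/\pi$. Let $\gamma$ be Euler's constant and $H_l$ the harmonic numbers. Condition (7) becomes
$$\int_0^\infty\chi^\mu\,dy<\vartheta\,G(\vartheta)^\mu\exp\frac{3p+1}{2p+1}.\tag{10}$$

**Step 1: a common comparison function.** Define
$$h(y)=1-cy\Lambda-0.342y-0.28y^2 .$$
We claim that
$$\chi\le h\ \text{ on }(0,1],\qquad G\ge h\ \text{ on }(0,0.3],\qquad G(1/3)>0.63 .\tag{11}$$

The classical formula $\int_0^\infty J_0(r\rho)^2\frac{\rho\,d\rho}{\rho^2+z^2}=I_0(rz)K_0(rz)$, valid for $\operatorname{Re}z>0$, gives $\chi=\frac4\pi\operatorname{Im}(I_0K_0)(re^{-i\pi/4})$. The Bessel series [DLMF, §10.31] then yield
$$\chi=\sum_{l\text{ even}}(-1)^{l/2}a_ly^l-c\sum_{l\text{ odd}}(-1)^{(l-1)/2}a_ly^l(\Lambda+d_l),$$
where
$$a_l=\frac{(2l)!}{2^l\,l!^4},\qquad d_l=\ln2-2\gamma+4H_l-2H_{2l}.$$
For $y\le1$ both series alternate with decreasing terms. Truncating after $l=4$ therefore gives an upper bound. The first claim follows from
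$$cd_1>0.342,\qquad y(\Lambda+d_3)\le d_3,\qquad a_2-a_4-ca_3d_3>0.28 .$$

Likewise, the series of the sine and cosine integrals give
$$G(y)=c\int_0^\infty\frac{e^{-yt}}{1+t^2}\,dt=\cos y-c\sum_{l\text{ odd}}(-1)^{(l-1)/2}\frac{y^l}{l!}(\Lambda-\gamma+H_l).$$
Keeping one term of this alternating sum gives $G-h\ge0.072y-0.22y^2\ge0$ for $y\le0.3$. Keeping three terms gives $G(1/3)>0.63$.

**Step 2: the tail.** Put $W=J_0^2+J_1^2$. Then $W'=-2J_1^2/X\le0$ and $(X^2W/2)'=XJ_0^2$. Integration by parts gives
$$\chi(r)=\frac8\pi\int_0^\infty W(r\rho)\frac{\rho^5\,d\rho}{(1+\rho^4)^2}.\tag{12}$$
So $\chi$ decreases, and $\chi\le h(1)=0.378$ for $r\ge\sqrt2$.

Let $U=\sqrt X J_0$ and $\varepsilon=1/(2X)$, so that $U''+(1+\varepsilon^2)U=0$. Sonin's function $U^2+U'^2/(1+\varepsilon^2)$ increases to its limit $c$. Hence
$$XW=U^2+(\varepsilon U-U')^2\le c\big(1+\varepsilon^2+\varepsilon\sqrt{1+\varepsilon^2}\big)\le c\big(1+\varepsilon+\varepsilon^2+\tfrac12\varepsilon^3\big).$$
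Inserting this into (12) gives, for $r\ge5/3$,
$$r\chi\le c\Big(\frac1{\sqrt2}+\frac1{\pi r}+\frac1{4\sqrt2\,r^2}+\frac1{16r^3}\Big)\le0.451+\frac{0.285}r .$$
Splitting at $r=5/3$, we obtain
$$T_\mu:=\int_1^\infty\chi^\mu dy\le\frac7{18}(0.378)^\mu+\int_0^{0.6}(0.451+0.285x)^\mu x^{\mu-3}dx .$$
Evaluating for $\mu=3,4$, and using $\chi\le0.378$ for larger $\mu$, gives
$$T_3<0.117,\qquad T_\mu\le0.027\,(0.378)^{\mu-4}\quad(\mu\ge4).\tag{13}$$

**Step 3: $\mu=3$.** Expanding $h^3$ and using $\int_0^1y^i\Lambda^l\,dy=l!/(i+1)^{l+1}$ gives $\int_0^1h^3<0.236$. Thus
$$\int_0^\infty\chi^3dy<0.353<\tfrac13(0.63)^3e^{16/11}.$$
By (11), this proves (10) with $\vartheta=1/3$.

**Step 4: $-\ln h$ is convex in $\sqrt y$ on $(0,1]$.** Put
$$w=-h'=c(\Lambda-1)+0.342+0.56y,\qquad\varrho=yw/h .$$
The derivative $(yw)'$ has its minimum at $y=c/1.12$, where it exceeds $0.06$. So $w>0$, $h$ decreases from $1$ to $0.378$, and $\varrho$ increases from $0$.

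We must show that $\varrho/\sqrt y$ increases. Logarithmic differentiation reduces this to
$$(\tfrac12+\varrho)\,w+0.56y\ge c=0.6366\ldots$$
On each interval below, $C\le\frac12+\varrho$ by the preceding row. The minimum of $Cw+0.56y$ is attained at the right endpoint, except in the last row, where it is attained at $y=0.84c/1.0304$.

| interval | $C$ | lower bound for $Cw+0.56y$ | lower bound for $\varrho$ at the right endpoint |
|---|---|---|---|
| $(0,0.1]$ | 0.5 | 0.669 | 0.150 |
| $[0.1,0.21]$ | 0.65 | 0.648 | 0.242 |
| $[0.21,0.3]$ | 0.742 | 0.642 | 0.298 |
| $[0.3,0.38]$ | 0.798 | 0.638 | 0.340 |
| $[0.38,1]$ | 0.84 | 0.637 | not needed |

This proves the convexity.

**Step 5: $\mu\ge4$.** Choose $\vartheta$ with $\varrho(\vartheta)=1/\mu$. By the table, $\vartheta<0.3$. This point maximizes $yh(y)^\mu$ on $(0,1]$, so
$$\Theta:=\vartheta h(\vartheta)^\mu\ge0.21\,h(0.21)^\mu\ge0.052\,(0.707)^{\mu-4}.$$
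By (13), $T_\mu\le0.52\,\Theta$. The tangent-line inequality from Step 4 gives
$$h(y)^\mu\le h(\vartheta)^\mu\exp\big(2-2\sqrt{y/\vartheta}\big),\qquad\text{so}\qquad\int_0^1h^\mu\le\frac{e^2}2\,\Theta .$$
Together with (11), this yields
$$\int_0^\infty\chi^\mu dy\le4.22\,\Theta<e^{22/15}\,\vartheta\,G(\vartheta)^\mu .$$
Since $(3p+1)/(2p+1)\ge22/15$ for $p\ge7$, condition (10) holds. The proof of Theorem 1 is complete. $\blacksquare$
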